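\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
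\newcommand{\fo}{\mathfrak{o}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\hN}{\widehat{N}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[The $p$-adic Langlands correspondence for $\GL_2(F)$]{\textbf{Twisted Jacquet functors and the $p$-adic Langlands correspondence for $\GL_2(F)$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The left adjoint of derived parabolic induction is the homology of the unipotent radical. For $\GL_2(F)$, with $p$ odd and $F \neq \Qp$ any finite extension of $\Qp$, we twist this functor by the characters of the unipotent radical and compute it on the completed cohomology of Shimura curves. The result is a symmetric power of the local Galois representation. From this we construct a $p$-adic local Langlands correspondence for $\GL_2(F)$. It is defined, also in families, for all two-dimensional Galois representations whose reduction has only scalar endomorphisms. It is injective, and it satisfies local-global compatibility: exactly if the reduction is irreducible, and up to finite dimensional constituents otherwise.
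\end{abstract}

\maketitle

\section{Introduction}

A $p$-adic Langlands correspondence for $G = \GL_2(F)$ should attach to a two-dimensional $p$-adic Galois representation $\rho$ of $F$ a unitary Banach representation $\Pi(\rho)$ of $G$, and $\Pi(\rho)$ should be what one finds in the completed cohomology of Shimura curves. For $F = \Qp$ this was achieved by Colmez and Emerton (\cite{Col}, \cite{Eme}). For larger $F$ the group $G$ has far too many representations to proceed by classification (cf.\ \cite{BP}). Candidates for $\Pi(\rho)$ are obtained from Hecke eigenspaces or by patching (\cite{CEG}). The basic problem is that they might depend on global choices.

The derived parabolic induction of Scherotzke and Schneider (\cite{SS}) does not at first seem relevant to this problem. Its adjoints, whose computation they left open, are now known to be given on admissible representations by the homology of the unipotent radical $N$ (\cite{Hey}, \cite{HMS}). They turn out to vanish on the representations in which one is most interested. But the $p$-adic characters of $N$ form a perfectoid polydisc. Twisting the homology by these characters spreads the left adjoint out to a sheaf on the polydisc, and this sheaf remembers the whole restriction of the representation to a Borel subgroup. This paper is about computing that sheaf for completed cohomology. Away from the origin it lives on the space of divisors of degree $d = [F:\Qp]$ on the Fargues--Fontaine curve, and we show that it is the $d$th symmetric power of $\rho$.

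The consequences are as follows. Let $p$ be odd. To every $\rho$ whose reduction $\bar\rho$ has only scalar endomorphisms we attach, by a local formula, an admissible unitary Banach representation $\Pi(\rho)$ which determines $\rho$. By Ribet's lemma this covers all absolutely irreducible $\rho$ whose semisimplified reduction is not scalar. The construction works over the whole deformation ring of $\bar\rho$. If a residually irreducible global representation $r$ restricts to $\rho$, then the completed cohomology of any Shimura curve split at the given place satisfies
\begin{equation*}
  \Hom_{\mathrm{Gal}}(r, \widehat{H}^1) \cong \Pi(\rho)^{\oplus m} \qquad\text{for some $m \geq 0$.}
\end{equation*}
For reducible $\bar\rho$ we prove this only up to finite dimensional constituents. The field $F$ may be ramified, and no further genericity is assumed. The precise statements are Thm.\ \ref{local}, Thm.\ \ref{global}, and Cor.\ \ref{banach}.

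The closest earlier work concerns coefficients modulo $p$ and unramified $F$. In \cite{BHHMS} the Abel--Jacobi map of \cite{Far} is used to attach to $\bar\rho$ a $(\varphi,\cO_F^\times)$-module on an open part of our polydisc, which for generic semisimple $\bar\rho$ is compared with Hecke eigenspaces. In \cite{BHHK} a representation of the mirabolic subgroup is attached to $\bar\rho$ by perfectoid methods when $d = 2$, in the hope that it occurs globally. The use of symmetric powers and of a Fourier transform is modelled on the construction of automorphic sheaves by Drinfeld and Laumon (\cite{Dri}, \cite{Lau}; see \cite{AL} for an $\ell$-adic Fourier transform on the Fargues--Fontaine curve and \cite{CW} for Kirillov models of modular curves). The passage to all deformations by density follows Colmez and Kisin (\cite{Col}, \cite{Kis}). Our main geometric input is the existence of Igusa stacks (\cite{Zha}, \cite{Kim}, \cite{DHKZ}).

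In section 2 we define the local objects, recall the global facts which we need, and state the results. Section 3 proves an inversion formula for the twisted homology. In section 4 we derive from the Igusa stack a relation between divisors of degrees $d-1$, $d$, and $d+1$. In section 5 we show that symmetric powers are the only solutions of this relation. The final section constructs the correspondence and returns to the adjoints of parabolic induction.

\section{The setting}\label{sec:setting}

Let $p > 2$, and let $F/\Qp$ be an extension of degree $d \geq 2$ with uniformizer $\varpi$, residue field $k = \bF_q$, absolute Galois group $\Gamma_F$, and cyclotomic character $\varepsilon$. We put $W := W(k)$. In $G := \GL_2(F)$ we have the subgroups
\begin{equation*}
  B := \begin{pmatrix} * & * \\ 0 & * \end{pmatrix} \supset P := \begin{pmatrix} 1 & * \\ 0 & * \end{pmatrix} \supset N := \begin{pmatrix} 1 & * \\ 0 & 1 \end{pmatrix} \supset N_m := \begin{pmatrix} 1 & p^{-m}\cO_F \\ 0 & 1 \end{pmatrix} .
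\end{equation*}
Except for Banach representations, all representations of these groups are on $p$-power torsion $W$-modules, and $N$ acts smoothly. We put
\begin{equation*}
  \ell^i(V) := \varinjlim_m H^i(N_m,V) = H_{d-i}(N,V) \otimes \eta \ .
\end{equation*}
The transition maps are corestrictions, the second identity is Poincar\'e duality, and $\eta$ is the character by which $B$ acts on $\varinjlim H^d(N_m,\bZ_p)$. Modulo $p$, and up to shift and twist, these are the cohomology groups of the left adjoint of derived parabolic induction (\cite{Hey}). They are computed by a filtered colimit of Koszul complexes, and $\ell^0$ is left exact.

A representation is called \emph{negligible} if $N$ acts trivially. Since $N$ is divisible, the negligible representations form a localizing subcategory. We write $\sim$ for isomorphism in the quotient category. A smooth $G$-representation $\pi$ satisfies $\pi^N = \pi^{\SL_2(F)}$. The image $\pi^c$ of $\ker(\pi \to \pi_{\SL_2(F)})$ in $\pi/\pi^{\SL_2(F)}$ has no nonzero negligible subobject or quotient, and $\pi^c \sim \pi$.

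A \emph{coefficient ring} is a complete noetherian local $W$-algebra $A$ with finite residue field $\bF$. We call a continuous $\rho : \Gamma_F \to \GL_2(A)$ \emph{Schur} if its reduction satisfies $\End_{\Gamma_F}(\bar\rho) = \bF$. For Galois representations ``irreducible'' always means absolutely irreducible.

We use the Fargues--Fontaine curve of $F$ over perfectoid $k$-spaces, for which we refer to \cite{FS} Chap.\ II. We write $H^0(\cE)$ for the space of sections of a bundle $\cE$. For $1 \leq e \leq d$ the space $H^0(\cO(e))$ is geometrically a perfectoid open polydisc $\bD^e$. Let $\Omega$ be the pullback of the bundle $\cO(1)$ from the curve of $\Qp$. It has degree $d$, and there is a trace map $\tr : H^0(\Omega) \to 1 + \cO^{\circ\circ}$. The pairing $(s,b) \mapsto \tr(bs)$ identifies $\hN := H^0(\Omega)$ with the space of continuous homomorphisms $N \to 1 + \cO^{\circ\circ}$. We let
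\begin{equation*}
  \psi_s \begin{pmatrix} 1 & b \\ 0 & 1 \end{pmatrix} := [\tr(bs)] \in W(\cO^+)^\times
\end{equation*}
be the Teichm\"uller lift of the character $s$. The complement $Z := \hN \setminus \{0\}$ is a quasicompact perfectoid space, and $Z/F^\times$ is the space $\Div^d$ of effective divisors of degree $d$.

A representation $\rho$ as above defines a local system on $\Div^1 = \Spd F/\varphi^{\bZ}$. The sum map identifies $\Div^m$ with $(\Div^1)^m/S_m$. Let $\rho^{(m)}$ be the sheaf of $S_m$-invariants in the direct image of $\rho^{\boxtimes m}$. Its stalk at $y_1 + \ldots + y_m$ consists of the tensors in $\rho_{y_1} \otimes_A \ldots \otimes_A \rho_{y_m}$ which are fixed by the stabilizer of $(y_1,\ldots,y_m)$. This stabilizer permutes a basis. Hence the stalks are free, and the formation of $\rho^{(m)}$ commutes with tensoring by $A$-modules. Let $\bB$ be the pro-\'etale sheaf $W(\cO)/W(\cO^{\circ\circ})$ on $Z$. For a discrete $A$-module $M$ we define
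\begin{equation*}
  \cK^i(\rho,M) := \eta^{-1} \otimes H^{i-1}(Z, \rho^{(d)} \otimes_A M \otimes_W \bB) \qquad\text{and}\qquad \cK(\rho,M) := \cK^d(\rho,M) \ .
\end{equation*}
These are $P$-representations: $\nu \in N$ acts by the function $s \mapsto \psi_s(\nu)^{-1}$, and $\mathrm{diag}(1,a)$ acts through $s \mapsto as$. For $d = 1$ the formula would give a twist of Colmez's $\widetilde{D}/\widetilde{D}^{++}$. The functors $\cK^i(\rho,-)$ form a $\delta$-functor and commute with filtered colimits.

We normalize class field theory so that a character $\xi$ of $F^\times$ corresponds to the local system on $\Div^1_{\bar k}$ associated with $\xi$ and the torsor $y \mapsto \mathrm{Isom}(\cO(1),\cO(y))$. Then $\xi^{(d)}$ is associated with $\xi$ and the torsor $Z \to \Div^d$, up to a local system coming from $k$. By Hilbert 90 the latter disappears after tensoring with $\bB$. Hence
\begin{equation}\label{f:twist}
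  \cK^i(\rho \otimes \xi, M) \cong \cK^i(\rho,M) \otimes (\xi \circ \det) \ .
\end{equation}

\begin{theorem}\label{local}
Let $\rho : \Gamma_F \to \GL_2(A)$ be Schur.
\begin{itemize}
  \item[i.] For every finite $A$-module $M$ there is a unique admissible smooth $A$-linear representation $\Pi(\rho,M)$ of $G$ with central character $\varepsilon \det\rho$ such that $\Pi(\rho,M) = \Pi(\rho,M)^c$ and $\Pi(\rho,M)|_P \sim \cK(\rho,M)$. The functor $\Pi(\rho,-)$ is fully faithful, and it is exact up to negligible representations.
  \item[ii.] If $\bar\rho$ is irreducible then $\Pi(\rho,M)|_P = \cK(\rho,M)$, and $\Pi(\rho,-)$ is exact.
\end{itemize}
\end{theorem}

Here ``finite'' means of finite cardinality. We extend $\Pi(\rho,-)$ to discrete modules by passing to the union. If $A = \fo$ is the ring of integers of a finite extension $L/\Qp$ then we put
\begin{equation*}
  \Pi(\rho) := \Hom_\fo(L/\fo, \Pi(\rho,L/\fo))[1/p] \ .
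\end{equation*}

Next we turn to the global side. Let $K$ be a totally real field with a place $v$ such that $K_v = F$. We choose a quaternion algebra over $K$ which is split at $v$ and at exactly one infinite place. Let $\Sh = \varprojlim_U \Sh_U$ be its tower of Shimura curves, which are proper over $K$. We fix a sufficiently small level $U^v$ away from $v$, and a maximal ideal $\fm$ of the spherical Hecke algebra whose Galois representation $\bar r : \Gamma_K \to \GL_2(\bF)$, with $\bF \supseteq k$, is irreducible. We suppose that
\begin{equation*}
  \tH := \varinjlim_{U_v} H^1(\Sh_{U^vU_v,\bar K}, W(\bF) \otimes \Qp/\bZ_p)_\fm
\end{equation*}
is nonzero. Its Tate module $\widehat{H}^1$ is the completed cohomology. Let $\bT$ be the completed Hecke algebra which acts faithfully on $\tH$. We recall the following facts.
\begin{itemize}
  \item[(A)] $\bT$ is a coefficient ring, and $\tH = r \otimes_\bT \tpi$ for a lift $r : \Gamma_K \to \GL_2(\bT)$ of $\bar r$ and a smooth $G$-representation $\tpi$ on a discrete $\bT$-module. The centre of $G$ acts by a character $\zeta : F^\times \to \bT^\times$.
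  \item[(B)] $\tH[p^n]$ is the $\fm$-part of $H^1(\Sh_{\bar K},W(\bF)/p^n)^{U^v}$. The module $\tpi$ is $p$-divisible, and $\tpi[p]$ is admissible and injective over every $N_m$.
  \item[(C)] If $\bar r|_{\Gamma_F}$ is irreducible then $\ell^0(\tpi[p^n]) = 0$ and $\tpi^N = 0$.
  \item[(D)] There is a v-stack $\mathcal{I}$ over $k$, with an action of the adelic group away from $v$ and an invariant map $i \mapsto \cE_i$ to the stack of rank two bundles, with the following property. The diamond $\Sh_F^\diamond/\varphi^\bZ$ over $\Div^1$ is, Hecke equivariantly, the moduli space of triples consisting of $x \in \Div^1$, $i \in \mathcal{I}$, and an embedding $\cO^2 \hookrightarrow \cE_i$ whose cokernel is a line bundle on $x$. The group $G$ acts through $\cO^2$.
\end{itemize}
Fact (A) follows from \cite{Car} and the Chebotarev theorem, as in \cite{Sch2} \S5. Fact (B) follows by Hochschild--Serre from the vanishing of $H^0$ and $H^2$ at $\fm$. Here one uses that $N$ acts freely on the tower, since a division algebra has only semisimple elements.

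For (C) recall that an eigenform of weight two with a unit eigenvalue of the operator $U_\varpi$ has a reducible Galois representation at $v$, by \cite{Ski} and weak admissibility. The finite level cohomology at $\fm$ lifts to characteristic zero. So $U_\varpi$ is locally nilpotent on $\tpi[p^n]^{N_0}$, which says that $\ell^0(\tpi[p^n]) = 0$. On a character $\xi \circ \det$ in $\tpi[p] \otimes \bar\bF_p$ the operator $T_\varpi$ has a nonzero eigenvalue. It lifts to a unit eigenvalue on a tame twist of an unramified principal series. One of the two eigenvalues of $U_\varpi$ on the latter would then be a unit.

Fact (D) is \cite{DHKZ} Thm.\ I for our Shimura datum, which is of abelian type. That theorem gives a Hecke equivariant identification of $\Sh_F^\diamond$ with the fibre product of the Igusa stack and the flag variety $\bP^1$ over the stack of bundles. The absolute Frobenius of the first factor acts trivially on it (this is part of the definition in \cite{Kim}), which gives the descent to $\Div^1$. We obtain $\mathcal{I}$ by trivializing the bundles at the other places above $p$. With the opposite sign convention for the Shimura datum one has to dualize the bundles, and we then let $g \in G$ act on the tower through ${}^tg^{-1}$.

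\begin{theorem}\label{global}
Suppose that $\rho := r|_{\Gamma_F}$ is Schur. Then there is a discrete $\bT$-module $M$ with finitely generated Pontryagin dual such that $\tpi^c \cong \Pi(\rho,M)$. If $\bar\rho$ is irreducible then, as $\bT[\Gamma_K \times G]$-modules,
\begin{equation*}
  \tH \cong r \otimes_\bT \Pi(\rho,M) \ .
\end{equation*}
\end{theorem}

\begin{corollary}\label{banach}
Let $\rho, \rho' : \Gamma_F \to \GL_2(\fo)$ be Schur.
\begin{itemize}
  \item[i.] $\Pi(\rho)$ is an infinite dimensional admissible unitary Banach representation of $G$.
  \item[ii.] $\Pi(\rho) \cong \Pi(\rho')$ if and only if $\rho[1/p] \cong \rho'[1/p]$.
  \item[iii.] Let $r_x$ be the specialization of $r$ at a point $x : \bT \to \fo$, and suppose that $r_x|_{\Gamma_F} \cong \rho$. Then there is an $m \geq 0$ such that $\Hom_{\Gamma_K}(r_x, \widehat{H}^1 \otimes_{W(\bF)} L)$ and $\Pi(\rho)^{\oplus m}$ are isomorphic modulo finite dimensional representations. They are isomorphic if $\bar\rho$ is irreducible.
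\end{itemize}
\end{corollary}

\section{The Fourier transform}

\subsection{The coefficients}

We fix $n \geq 1$ and an algebraically closed perfectoid field $C \supseteq k$ with a pseudo-uniformizer $t$. Until the end of section 5 all spaces are base changed to $C$. We put
\begin{equation*}
  \bA := W(\cO^+)/(p^n,[t]) \qquad\text{and}\qquad \Lambda := W(\cO_C)/(p^n,[t]) \ .
\end{equation*}
Modules over these rings are almost modules with respect to the ideal $\mathfrak{t} = ([t^{1/p^\infty}])$ of $W(\cO_C)$. When an honest module is needed we represent $E$ by $E_! := \mathfrak{t} \otimes E$. The ring $\bA$ is flat over $\bZ/p^n$, and $\bA/p = \cO^+/t$. This allows us to reduce most statements to the case $n = 1$.

A \emph{test space} is a strictly totally disconnected perfectoid space $S$. For any affinoid perfectoid $S' \to S$ the map $\bA(S) \to \bA(S')$ is flat, and it is faithfully flat if $S' \to S$ is surjective (\cite{Sch3} Prop.\ 7.23). By a \emph{sheaf} $\cG$ on a diamond $Y$ we mean a family of $\bA(S)$-modules $\cG(S)$, for test spaces $S \to Y$, which is compatible with base change. Flat descent and the almost acyclicity of $\cO^+$ give the following standard properties (cf.\ \cite{Man} \S3).
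\begin{itemize}
  \item[--] Sheaves form an abelian category and satisfy v-descent. Pullback is exact, and exactness can be checked on the fibres at geometric points.
  \item[--] On a locally spatial $Y$ a sheaf defines an \'etale sheaf, whose \'etale and v-cohomology agree. For spatial $Y$ this cohomology commutes with filtered colimits of sheaves, cofiltered limits of spaces, and base change along maps of test spaces.
\end{itemize}
We let $R\Gamma_c(Y,-)$ be the colimit of the cohomologies with support in closed quasicompact subsets. All spaces to which we apply it are increasing unions of specialization stable open subsets of spatial diamonds. For them it commutes with filtered colimits and with base change along test spaces, and there is the usual excision triangle for a specialization stable open subset.

Let $Y \to \bar Y$ be an $N$-torsor. Over a quasicompact open subset of $\bar Y$ the space $Y/N_m$ is a disjoint union of finite \'etale covers. Hence $R\Gamma_c(Y/N_m,\cG) = R\Gamma_c(\bar Y, \cG \otimes \bZ[N/N_m])$. Passing to the colimit along the trace maps and using Hochschild--Serre we obtain
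\begin{equation}\label{f:torsor}
  \ell^a(H^b_c(Y,\cG)) \Longrightarrow \varinjlim_m H^{a+b}_c(Y/N_m,\cG) = H^{a+b}_c(\bar Y,\cG) \ .
\end{equation}

\begin{lemma}\label{disc}
Let $u = (u_1,\ldots,u_e)$ be the coordinates of $\bD^e$.
\begin{itemize}
  \item[i.] $H^i_c(\bD^e,\cG) = 0$ for any sheaf $\cG$ and any $i > e$.
  \item[ii.] $R\Gamma_c(\bD^e,\bA) = R\Gamma_{([u])}R\Gamma(\bD^e,\bA)$ is a flat module $Q$ placed in degree $e$. The natural map from the local cohomology $H^e_{(u)}((\cO_C/t)[u^{1/p^\infty}])$ to $Q/p$ is an isomorphism. For spatial $Y$ we have $H^{i+e}_c(Y \times \bD^e,\bA) = H^i(Y,\bA) \otimes Q$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $n = 1$.

i. The trace maps for finite extensions of a perfectoid field are almost surjective. Hence $\cG$ has no higher Galois cohomology at any point, and its cohomology can be computed on the underlying topological space. After extension by zero we are on the closed unit polydisc, which is a spectral space of dimension $e$.

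ii. The functor $R\Gamma_{(u)}$ is the colimit over $j$ of the Koszul complexes on $u_1^j,\ldots,u_e^j$. On a quasicompact subset the $u_i$ are nilpotent in $\bA$. Outside a large quasicompact subset some $u_i$ locally divides any given root of $t$. So $R\Gamma_{(u)}$ fixes $R\Gamma_c(Y \times \bD^e,\bA)$ and kills the cone of $R\Gamma_c \to R\Gamma$. The product of $Y$ with the closed polydisc of radius $|c|$ has the cohomology $R\Gamma(Y,\bA)[(u/c)^{1/p^\infty}]$. Consider the map into it from $R\Gamma(Y,\bA)[u^{1/p^\infty}]$. Looking at each multidegree we see that, on the $j$th Koszul complexes, the cohomology of its cone is killed by a power of $c$ which only depends on $j$ and $e$. Now let $|c| \to 1$ and then $j \to \infty$.
\end{proof}

\subsection{The inversion formula}

For a smooth $N$-representation $V$ over $\Lambda$ we define the \emph{twisted Jacquet sheaves} $J^i(V)$ on $\hN$ by
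\begin{equation*}
  J^i(V)(S \xrightarrow{s} \hN) := \ell^i(V \otimes \bA(S) \otimes \psi_s) \ .
\end{equation*}
Their fibres at the origin are the $\ell^i(V)$. In the other direction we let $N$ act on a sheaf $\cG$ on $\hN$ by the inverse of the universal character $\psi$, and we put $\Phi^i(\cG) := \eta^{-1} \otimes H^i_c(\hN,\cG)$. Under these functors $P$-representations correspond to $F^\times$-equivariant sheaves.

Suppose that $N$ acts on a module $E$ over a geometric point by $\psi_s$ with $s \neq 0$. Then
\begin{equation}\label{f:char}
  \ell^*(E) = 0 \ .
\end{equation}
Indeed, $N$ acts trivially on $\ell^*(E)$. So for $n = 1$ this module is killed by all the elements $\psi_s(\nu/p^j) - 1 = (\psi_s(\nu) - 1)^{1/p^j}$. In particular, the functors $J^i(-)|_Z$ vanish on negligible representations and pass to the quotient category.

\begin{proposition}\label{inversion}
There are natural spectral sequences, compatible with the action of $P$,
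\begin{equation*}
  \Phi^a(J^b(V)) \Longrightarrow V[-d] \qquad\text{and}\qquad J^a(\Phi^b(\cG)) \Longrightarrow \cG[-d] \ .
\end{equation*}
\end{proposition}
\begin{proof}
The functor $R\Gamma_c$ commutes with filtered colimits of Koszul complexes. For a sheaf $\mathcal{M}$ on $\hN_S$ with a smooth $N$-action we therefore have two spectral sequences with the terms $H^a_c(\ell^b\mathcal{M})$ and $\ell^a(H^b_c\mathcal{M})$ and with the same abutment.

First take $\mathcal{M} = V \otimes \psi$. Let $I$ be the union of the Iwasawa algebras $(\bZ/p^n)[[N_m]]$, and let $\mathfrak{n}$ be the augmentation ideal for $N_0$. By Lemma \ref{disc}.ii we have $R\Gamma_c(\hN,\mathcal{M}) = V \otimes R\Gamma_{\mathfrak{n}}(I)$. The homology of $N$ with these coefficients is $V \otimes^{\mathbf{L}}_I R\Gamma_{\mathfrak{n}}(I) = V$, because $V$ is $\mathfrak{n}$-power torsion. So the abutment is $V \otimes \eta$ in degree $d$.

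Secondly, for $s \in \hN(S)$, take $\mathcal{M} = \cG \otimes \psi^{-1}\psi_s$. By \eqref{f:char} the sheaves $\ell^b\mathcal{M}$ are supported on the graph of $s$, where $N$ acts trivially. So the abutment is $\cG(S) \otimes \eta$ in degree $d$.
\end{proof}

\begin{corollary}\label{thin}
If $J^0(V)$ is supported on a closed subdiamond isomorphic to $\bD^{d-1}$ then $J^0(V) = 0$.
\end{corollary}
\begin{proof}
We embed $V$ into its tensor product $V'$ with the smooth regular representation of $N$. Then $J^0(V) \subseteq J^0(V')$, and $J^b(V') = 0$ for $b > 0$. By the first spectral sequence $\Phi^a(J^0(V')) = 0$ for $a \neq d$. Hence the edge map $\cG \to J^0\Phi^d(\cG)$ of the second one is bijective for $\cG = J^0(V')$. By naturality it is injective for $\cG = J^0(V)$. But $\Phi^d(J^0(V)) = 0$ by Lemma \ref{disc}.i.
\end{proof}

\section{The Hecke relation}

Let $\fa \subseteq \bT$ be an open ideal containing $p^n$. We put $A := \bT/\fa$ and let $\rho$ be the reduction of $r|_{\Gamma_F}$ modulo $\fa$. The sheaf $J^0(\tpi[\fa] \otimes_W \Lambda)|_Z$ descends to a sheaf of $A$-modules $\cW$ on $\Div^d$. We indicate pullbacks of sheaves by writing the variables as subscripts.

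\begin{proposition}\label{hecke}
\begin{itemize}
  \item[i.] There is a sheaf of $A$-modules $\cW^+$ on $\Div^{d+1}$ together with an injection
\begin{equation*}
  \cW^+_{x+D} \hookrightarrow \rho_x \otimes_A \cW_D
\end{equation*}
of sheaves on $\Div^1 \times \Div^d$. It is bijective wherever $x \notin D$.
  \item[ii.] Let $D'$ be a geometric point of $\Div^{d-1}$ with field $C'$. Let $\mathcal{C}$ be the cokernel of $\cW^+_{2y+D'} \to \rho_y \otimes_A \cW_{y+D'}$, viewed as a sheaf in $y \in \Div^1_{C'}$. Put $\chi := \zeta\varepsilon^{-1}$. Then $\chi^{-1} \otimes_A \mathcal{C}$ embeds into a constant sheaf, that is, a sheaf pulled back from $C'$.
\end{itemize}
\end{proposition}

The proof occupies this section.

\subsection{The open cell}

Let $(x,D)$ be a point with values in a test space $S$. We put
\begin{equation*}
  \cE_D := \cO \oplus \Omega^{-1}(D) \qquad\text{and}\qquad N_D := \Hom(\Omega^{-1}(D),\cO) = H^0(\Omega(-D)) \ ,
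\end{equation*}
and we write $\psi$ for the character $[\tr]$ of $H^0(\Omega)$ and of its subgroups. A lift $s \in Z(S)$ of $D$ identifies $(\cE_D,N_D,\psi)$ with $(\cO^2,N,\psi_s)$. Nothing below depends on this lift.

Let $Y \to S$ be the space of pairs $(i, \cE_D \hookrightarrow \cE_i)$ with cokernel a line bundle on $x$. By (D) it is a base change of $\Sh$, hence spatial. It maps to the projective line of such modifications of $\cE_D$. Let $Y^\infty$ be the fibre over the point where $\cE_i = \cO(x) \oplus \Omega^{-1}(D)$. Its complement $Y^\circ$ is the locus where $\cO$ remains a subbundle of $\cE_i$. For $Y' = Y^\circ$, $Y$, or $Y^\infty$ the equivariant sheaf $\bA \otimes \psi$ descends to a sheaf $\Psi$ on $Y'/N_m$, and we put $h^j(Y') := \varinjlim_m H^j_c(Y'/N_m,\Psi)$. These modules form sheaves on $\Div^1 \times \Div^d$. We have the exact sequence
\begin{equation}\label{f:les}
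  h^0(Y^\infty) \longrightarrow h^1(Y^\circ) \longrightarrow h^1(Y) \longrightarrow h^1(Y^\infty)
\end{equation}
and the spectral sequences $\ell^a(H^b_c(Y',\bA) \otimes \psi) \Rightarrow h^{a+b}(Y')$. Everything is equivariant for the adelic group away from $v$ and for the centre of $G$.

The primitive comparison theorem (\cite{Sch1} Thm.\ 5.1) gives $H^b(Y,\bA) = H^b(\Sh_{\bar K},\bZ/p^n) \otimes \bA(S)$. The dependence on $x$ is given by the Galois action. For $b = 0$ this representation is negligible. Hence
\begin{equation}\label{f:middle}
  h^1(Y) = \ell^0(H^1(\Sh_{\bar K},\bZ/p^n)_x \otimes \bA(S) \otimes \psi) \ .
\end{equation}

On $Y^\circ$ the map $\Omega^{-1}(D) \to \cE_i/\cO$ identifies the target with $\Omega^{-1}(x+D)$. Therefore $Y^\circ$ is an $N_D$-torsor over the space $\bar Y$ of pairs consisting of $i \in \mathcal{I}$ and an extension
\begin{equation*}
  0 \longrightarrow \cO \longrightarrow \cE_i \longrightarrow \Omega^{-1}(x+D) \longrightarrow 0 \ .
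\end{equation*}
It is the torsor of splittings over $\Omega^{-1}(D)$. Its pushout along $N_D \subseteq H^0(\Omega)$ is the torsor of splittings over $\Omega^{-1}$. Hence both $\bar Y$ and the descent of $\Psi$ to $\bar Y$ only depend on the divisor $x + D$. The group $N_D$ acts on the affine line of modifications by translations. So $\bar Y$ is the increasing union of the quotients by $N_m$ of the parts of $Y^\circ$ above suitable open discs, and \eqref{f:torsor} applies. It shows that
\begin{equation}\label{f:open}
  h^1(Y^\circ) = H^1_c(\bar Y,\Psi) \quad\text{descends along the v-cover $\Div^1 \times \Div^d \to \Div^{d+1}$.}
\end{equation}

\subsection{The boundary}

The action of $N_D$ on $Y^\infty$ extends to the group
\begin{equation*}
  \bU := \Hom(\Omega^{-1}(D),\cO(x)) = H^0(\Omega(x-D)) \cong \bD^1_S \ .
\end{equation*}
The quotient $\bU/N_D$ is the affine line over the untilt $x$. We let $N_D$ act on $Q := H^1_c(\bU,\bA)$ by translations.

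\begin{lemma}\label{line}
\begin{itemize}
  \item[i.] $\ell^j(Q) = 0$ for $j \neq 1$, and $\ell^1(Q) = \varepsilon_x^{-1} \otimes \bA(S)$. Translations by $\bU(S)$ act trivially on $\ell^1(Q)$.
  \item[ii.] If $S$ is a geometric point and $x \notin D$ then $\ell^*(Q \otimes \psi) = 0$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{f:torsor} these groups are $H^{*+1}_c(\bU/N_D,\bA)$ and $H^{*+1}_c(\bU/N_D,\Psi)$, respectively. So i.\ follows from the primitive comparison theorem for $\bP^1$.

For ii.\ we may assume that $n = 1$. The pushout of the torsor $\bU \to \bU/N_D$ to $H^0(\Omega)$ is $H^0(\Omega(x))$. Its further pushout along the trace is $H^0(\cO(1)(\bar x))$, formed on the curve of $\Qp$, where $\bar x$ is the image of $x$. This torsor over the affine line depends neither on $D$ nor on $F$. We may therefore compute with $F = \Qp$ and any point $D \neq \bar x$.

Then $\bU = 1 + \cO^{\circ\circ}$ with coordinate $z$. We have $N_D = \alpha^{\Qp}$ and $\psi(\alpha^b) = \beta^b$ for two elements $\alpha, \beta \neq 1$ with $\beta \notin \alpha^{\Qp}$. By Lemma \ref{disc}.ii and the duality between functions and measures, the map
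\begin{equation*}
  f \longmapsto \big( a \mapsto \mathrm{res}_{z=1}(z^{-a} f \, dz/z) \big)
\end{equation*}
identifies $Q$ with the module of locally constant functions with compact support on $\Qp$. The residue is invariant under translations. Hence $\alpha^b$ acts on $Q \otimes \psi$ by multiplication with the function $a \mapsto (\alpha^{\pm a}\beta)^b$. On a compact set of $a$ the numbers $|\alpha^{\pm a}\beta - 1|$ are bounded away from zero. The argument for \eqref{f:char} now applies to the functions supported in this set.
\end{proof}

Put $V^j := H^j(Y^\infty,\bA)$. Let $N' \subseteq \bU$ be a second subgroup of the form $H^0(\Omega(x-D-x'))$, and let $N_D \times N'$ act on $Y^\infty \times \bU$ by $(\nu,\nu')(z,u) := (\nu z, u - \nu + \nu')$. In the coordinates $(uz,u)$ the first factor is moved by $\nu'$ instead of $\nu$. By Lemma \ref{disc}.ii we obtain two descriptions of the $N_D \times N'$-representation $H^{j+1}_c(Y^\infty \times \bU,\bA)$:
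\begin{equation}\label{f:shear}
  (V^j \text{ as an $N_D$-module}) \otimes Q \ \cong \ (V^j \text{ as an $N'$-module}) \otimes Q \ .
\end{equation}
On both sides $N_D$ and $N'$ act on $Q$. We twist by the character $\psi$ of $N_D$ and apply $\ell$ for both groups. On the left side we begin with $N'$. By Lemma \ref{line}.i and the flatness of $Q$, the result in degree $a+1$ is $\ell^a(V^j \otimes \psi) \otimes \varepsilon_{x'}^{-1}$.

Suppose first that $S$ is a geometric point and $x \notin D$. On the right side we begin with $N_D$ and obtain zero by Lemma \ref{line}.ii. Hence
\begin{equation}\label{f:off}
  h^*(Y^\infty) = 0 \qquad\text{if $x \notin D$.}
\end{equation}
The same computation shows, for a fixed geometric point $x$, that the sheaves $J^0(V^j)$ are supported on $H^0(\Omega(-x)) \cong \bD^{d-1}$. They vanish by Cor.\ \ref{thin}. So for all $(x,D)$ we have
\begin{equation}\label{f:low}
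  h^0(Y^\infty) = 0 \qquad\text{and}\qquad h^1(Y^\infty) = \ell^1(V^0 \otimes \psi) \ .
\end{equation}

Suppose now that $(x,D) = (y,y+D')$ as in Prop.\ \ref{hecke}.ii. Then $\bU = H^0(\Omega(-D'))$ is independent of $y$, and $\psi$ is a character of all of $\bU$. Moreover $Y^\infty$ is the space of pairs $(i, \cE_i \cong \cE_{D'}(y))$, where $\cE_{D'} := \cO \oplus \Omega^{-1}(D')$. A choice of isomorphism $\cO(1) \cong \cO(y)$ identifies it with the space $Y_1$ of pairs $(i, \cE_i \cong \cE_{D'} \otimes \cO(1))$, which is defined over $C'$. A different choice changes this identification by the action of the centre of $G$. Hence $h^1(Y^\infty)$ is the twist of
\begin{equation*}
  \mathcal{T}_y := \ell^1(H^0(Y_{1,S},\bA) \otimes \psi) \ , \quad\text{formed for the group $N_{y+D'}$,}
\end{equation*}
by the torsor $\mathrm{Isom}(\cO(1),\cO(y))$ and the action of the centre. We apply \eqref{f:shear} to $Y_1$ with $N' = N_{y'+D'}$. Multiplication by the function $\psi(u)^{\pm 1}$ on $\bU$ turns the twist by $\psi|_{N_D}$ into the twist by $\psi|_{N'}$. So we obtain a natural isomorphism $\mathcal{T}_y \otimes \varepsilon_{y'}^{-1} \cong \varepsilon_y^{-1} \otimes \mathcal{T}_{y'}$. Taking for $y'$ a fixed $C'$-point we see that
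\begin{equation}\label{f:const}
  \varepsilon \otimes \mathcal{T} \quad\text{is a constant sheaf.}
\end{equation}

\begin{proof}[Proof of Prop.\ \ref{hecke}]
By \eqref{f:low} the sequence \eqref{f:les} begins with zero. We tensor it over $W$ with $W(\bF)$, take $U^v$-invariants, pass to the $\fm$-part, and take the $\fa$-torsion. These operations are left exact. They commute with $\ell^0$ and with flat base change, since $U^v$ acts smoothly and $\fa$ is finitely generated. By \eqref{f:middle}, (A), and (B) they turn $h^1(Y)$ into $\rho_x \otimes_A \cW_D$. By \eqref{f:open} they turn $h^1(Y^\circ)$ into the pullback of a sheaf $\cW^+$ on $\Div^{d+1}$. The cokernel embeds into $h^1(Y^\infty) \otimes_W W(\bF)$. So i.\ follows from \eqref{f:off}. The centre acts on the cokernel by $\zeta$, and so ii.\ follows from \eqref{f:const}.
\end{proof}

\section{The symmetric power}

\subsection{Rigidity}

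We put $\cD := \Div^1_C$. For a finite set $\Sigma \subset \cD(C)$ let $\cD^m_\Sigma \subseteq \cD^m$ be the open subspace of tuples of pairwise distinct points outside $\Sigma$. A $\Lambda$-module $V$ with an action of a finite quotient of $\Gamma_F^m$ defines a sheaf $\underline{V}$ on $\cD^m$.

\begin{lemma}\label{rigid}
\begin{itemize}
  \item[i.] The functor $V \mapsto \underline{V}|_{\cD^m_\Sigma}$ is fully faithful.
  \item[ii.] A map of sheaves $\cG \to \underline{V}$ on $(\cD \setminus \Sigma)^m$ is zero if it vanishes on $\cD^m_{\Sigma'}$ for some $\Sigma' \supseteq \Sigma$.
\end{itemize}
\end{lemma}
\begin{proof}
ii. Let $m = 1$. Near a $C$-point the sheaf $\underline{V}$ is constant, and the germ of any section is the germ of a constant section. Hence no nonzero subsheaf is supported at finitely many $C$-points. For general $m$ we apply this to the image of the map, one variable at a time, with the other variables fixed at geometric points.

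i. Using a presentation of the source by free modules over the group ring, it suffices to show that the sections of $\underline{V}$ on $\cD^m_\Sigma$ are the invariants in $V$. Suppose that this is known for $m = 1$ and all $C$. Then a section is constant along the geometric fibres of $\cD^m_\Sigma \to \cD^{m-1}_\Sigma$, with values in the invariants of the last factor $\Gamma_F$. So it descends, and we conclude by induction. For $m = 1$ we may replace $F$ by a finite Galois extension and assume that the action is trivial. We may also assume that $pV = 0$.

We have $\cD = (\bD^1 \setminus \{0\})/F^\times$, where $\bD^1 = H^0(\cO(1))$ is the universal cover of a Lubin--Tate group. In its coordinate $u$ the element $\varpi$ acts by $u \mapsto u^q$. The preimage of $\Sigma$, together with $0$, is a finite union of lines $Fz$ with $z \in \bD^1(C)$. Its intersection $T$ with a disc of radius $< 1$ is a finite union of compact sets $\cO_F z$. For such a set put
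\begin{equation*}
  g_j := \prod_{a \in \cO_F/\varpi^j} (u - u(az))^{1/q^j} \ .
\end{equation*}
We have $|u(az) - u(bz)| = |u(z)|^{q^i}$ if $a - b$ has valuation $i$. For given $b$ and $i < j$ there are $q^{j-i}(1 - 1/q)$ such classes $a$. Hence $|g_j| \leq |u(z)|^{j(1-1/q)}$ on $\cO_F z$. At any other point $|g_j|$ lies between the distance to $\cO_F z$ and $\max(1,|u|)$. We multiply these functions for the various $z$, rescale, extract $p$-power roots, and then let $j$ be large. For any given disc around $0$ this produces functions $g$ which are bounded by $1$ on that disc, satisfy $|g| < |t|$ on $T$, and have absolute value arbitrarily close to $1$ at any given point of the disc outside $T$.

Let $\bP$ be the perfectoid projective line with coordinate $u$. Its standard covering shows that $R\Gamma(\bP,\underline{V}) = V$. Let $f$ be a section on $\bP \setminus T$. After subtracting a constant it vanishes outside some disc. For $g$ as above, $gf$ vanishes near $T$ and so extends to $\bP$. It then is constant, hence zero. Therefore all fibres of $f$ are almost zero. This proves that $H^0_T(\bP,\underline{V}) = H^1_T(\bP,\underline{V}) = 0$.

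By excision the pullback of a section on $\cD \setminus \Sigma$ extends uniquely to $\bD^1$. The extension is constant near $0$ and invariant under $u \mapsto u^q$. So it is constant.
\end{proof}

Now let $A$ be a finite coefficient ring killed by $p^n$, and let $\rho : \Gamma_F \to \GL_2(A)$ be Schur. Since $p$ is odd we have $\End_A(\rho) = A \oplus \mathrm{ad}^0\rho$, where $\mathrm{ad}^0\rho = \Sym^2\rho \otimes \det\rho^{-1}$ is selfdual. By d\'evissage we see that
\begin{equation}\label{f:schur}
  \mathrm{ad}^0\rho \otimes_A E \quad\text{has neither invariants nor coinvariants under $\Gamma_F$}
\end{equation}
for any $A$-module $E$. The same holds after twisting by a residually trivial character. In the following $E$ denotes a $\Lambda$-module with an $A$-action, and maps are $A$-linear. By \eqref{f:schur} and Lemma \ref{rigid}.i the functor $E \mapsto \rho^{\boxtimes m} \otimes_A E$ to sheaves on $\cD^m_\Sigma$ is fully faithful. The pullback of $\rho^{(m)} \otimes_A E$ to $\cD^m$ embeds into $\rho^{\boxtimes m} \otimes_A E$. So Lemma \ref{rigid}.ii implies that
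\begin{equation}\label{f:ff}
  E \longmapsto \rho^{(m)} \otimes_A E \quad\text{is fully faithful.}
\end{equation}

\subsection{The solutions of the Hecke relation}

\begin{proposition}\label{sym}
In the situation of Prop.\ \ref{hecke} suppose that $\rho$ is Schur. Then $\cW \cong \rho^{(d)} \otimes_A E$ for some $E$, and $\chi^{-1}\det\rho$ acts trivially on $E$.
\end{proposition}
\begin{proof}
\textit{Step 1: Distinct points.} For $x \notin y + D'$, Prop.\ \ref{hecke}.i gives an injection
\begin{equation*}
  \rho_x \otimes \cW_{y+D'} \cong \cW^+_{x+y+D'} \hookrightarrow \rho_y \otimes \cW_{x+D'} \ ,
\end{equation*}
which is bijective if $y \notin x + D'$. We fix a set $\Sigma = \{x_1,\ldots,x_d\}$ of $d$ distinct $C$-points and replace the variables $y_1,\ldots,y_d$ one after the other by $x_1,\ldots,x_d$. This gives an injection
\begin{equation*}
  \beta_\Sigma : \rho_{x_1} \otimes \ldots \otimes \rho_{x_d} \otimes \cW_{y_1+\ldots+y_d} \hookrightarrow \rho_{y_1} \otimes \ldots \otimes \rho_{y_d} \otimes \cW_{x_1+\ldots+x_d}
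\end{equation*}
on $(\cD \setminus \Sigma)^d$ which is bijective on $\cD^d_\Sigma$. So, on $\cD^d_\Sigma$, the pullback of $\cW$ is a direct summand of $\rho^{\boxtimes d} \otimes \cW_{x_1+\ldots+x_d}$. By full faithfulness it has the form $\rho^{\boxtimes d} \otimes E$. For varying $\Sigma$ these identifications glue, again by full faithfulness, to one on $\cD^d_\emptyset$.

It follows that the pullback of $\cW^+$ to $\cD^{d+1}_\emptyset$ is $\rho^{\boxtimes (d+1)} \otimes E$. Its $S_{d+1}$-equivariant structure is the permutation of the factors, tensored with some action $\theta$ of $S_{d+1}$ on $E$.

\textit{Step 2: Extension across the diagonals.} We insert $\cW_{x_1+\ldots+x_d} = \rho_{x_1} \otimes \ldots \otimes \rho_{x_d} \otimes E$ into $\beta_\Sigma$. On $\cD^d_\Sigma$ the map $\beta_\Sigma$ then is the identity on the factors $\rho$, tensored with $\theta(w)$ for a certain permutation $w$. We write $\theta(w)^{-1}\beta_\Sigma$ as a matrix with respect to a basis of $\rho_{x_1} \otimes \ldots \otimes \rho_{x_d}$. It is scalar on $\cD^d_\Sigma$, hence everywhere by Lemma \ref{rigid}.ii. Its diagonal entry is an injection which extends the identification of Step 1. By the same lemma these injections glue. So we have injections
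\begin{equation}\label{f:embed}
  \cW_{y_1+\ldots+y_d} \hookrightarrow \rho^{\boxtimes d} \otimes E \qquad\text{and}\qquad \cW^+_{y_0+\ldots+y_d} \hookrightarrow \rho^{\boxtimes(d+1)} \otimes E
\end{equation}
on $\cD^d$ and $\cD^{d+1}$, the second being induced by the first. Once more by Lemma \ref{rigid}.ii they are equivariant for $S_d$ and $S_{d+1}$, acting on the targets with the twist by $\theta$. We may assume that $E \neq 0$.

\textit{Step 3: The action $\theta$ is trivial.} Let $E = E^+ \oplus E^-$ be the eigenspace decomposition for the transposition $(01)$. We fix a multiplicity free $D' \in \Div^{d-1}(C)$ and let $y$ vary outside $D'$. Then $\rho_y \otimes \cW_{y+D'} = \rho_y \otimes \rho_y \otimes \rho^{(d-1)}_{D'} \otimes E$. On the diagonal $y_0 = y_1$ the transposition acts trivially on the pullback of $\cW^+$. Hence its $(-1)$-eigenspace
\begin{equation*}
  \big( (\det\rho \otimes E^+) \oplus (\Sym^2\rho \otimes E^-) \big) \otimes \rho^{(d-1)}_{D'}
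\end{equation*}
injects into the cokernel $\mathcal{C}$. By Prop.\ \ref{hecke}.ii and Lemma \ref{rigid}.i the group $\Gamma_F$ acts on it through $\chi$. If $E^- \neq 0$ then $\Gamma_F$ acts by scalars on $\mathrm{ad}^0\bar\rho$. Every element has the eigenvalue $1$ there, so the action is trivial. This contradicts \eqref{f:schur}. Hence $E = E^+$. The transpositions are conjugate and generate $S_{d+1}$, so $\theta$ is trivial. We also see that $\chi^{-1}\det\rho$ acts trivially on $E$. In particular it is residually trivial.

\textit{Step 4: Multiple points.} The first map in \eqref{f:embed} is now equivariant for the untwisted action. It therefore defines an injection $\cW \hookrightarrow \rho^{(d)} \otimes E$. We show that this is bijective at every geometric point $D$, by descending induction on the number of distinct points in $D$. The multiplicity free case is Step 1. Otherwise write $D = my_0 + D''$ with $m \geq 2$ and $y_0 \notin D''$. We choose $x \notin D$, put $D' := (m-2)y_0 + D'' + x$, and let $y$ vary outside $D'' + x$. The divisor $y + D'$ has more distinct points than $D$, even for $y = y_0$. By induction
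\begin{equation*}
  \mathcal{S}_y := \rho^{(d+1)}_{2y+D'} \otimes E \ \subseteq \ \rho_y \otimes \rho^{(d)}_{y+D'} \otimes E = \rho_y \otimes \cW_{y+D'} \ .
\end{equation*}
Consider the composite of $\chi^{-1} \otimes \mathcal{S} \to \chi^{-1} \otimes \mathcal{C}$ with the embedding into a constant sheaf. Outside $y_0$ the sheaf $\mathcal{S}$ is the tensor product of $\Sym^2\rho$ and a constant module. So the composite vanishes there by \eqref{f:schur} and Lemma \ref{rigid}.i. By Lemma \ref{rigid}.ii it vanishes at $y_0$ as well. This means that $\cW^+_{D+x}$ contains $\rho^{(d+1)}_{D+x} \otimes E = \rho_x \otimes \rho^{(d)}_D \otimes E$. On the other hand $\cW^+_{D+x} = \rho_x \otimes \cW_D$. The two descriptions are compatible by the $S_{d+1}$-equivariance of \eqref{f:embed}. Hence $\cW_D = \rho^{(d)}_D \otimes E$.
\end{proof}

\section{The correspondence}

\subsection{Modular points}

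Let $\bar\rho : \Gamma_F \to \GL_2(\bF)$ be Schur, with universal deformation ring $R$. We call a point $x : R \to \overline{\mathbb{Q}}_p$ \emph{modular} if $\rho_x$ is a twist of $r_f|_{\Gamma_F}$ by a character. Here $f$ is an eigenform which contributes to the cohomology of some Shimura curve as in section \ref{sec:setting}, and $\bar r_f$ is irreducible. We use two known results.
\begin{itemize}
  \item[(E)] $R$ is reduced and $p$-torsionfree. The potentially Barsotti--Tate points with irreducible Weil--Deligne representation are Zariski dense in $R$ (\cite{BIP} \S1 and \S6, building on \cite{EP}).
  \item[(F)] Let $R^\tau \neq 0$ be the potentially Barsotti--Tate quotient of $R$ of inertial type $\tau$. Up to unramified twist, $\bar\rho$ is the restriction at all places above $p$ of an irreducible automorphic representation for a definite unitary group of rank two. This group is attached to a CM extension $K'/K$ in which all places of $K$ above $p$ split and have completion $F$. The patched module formed from the automorphic forms of trivial weight and of type $\tau$ at all these places is faithful over $R^\tau$ (\cite{GK} App.\ A and \S4.3--4.5).
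\end{itemize}

\begin{lemma}\label{dense}
An element of $R$ which vanishes at all modular points is zero.
\end{lemma}
\begin{proof}
By (E) it suffices to show that it vanishes in $R^\tau$ for every cuspidal type $\tau$. After a quadratic base change we may assume in (F) that $K$ has two places $v \neq v'$ above $p$. Let $\Pi$ be the base change to $\GL_2/K'$ of an eigenform used in the patching. Its central character has finite order and is trivial on the ideles of $K$. So it equals $\xi^c/\xi$ for a character $\xi$ of finite order. Then $\Pi \otimes \xi$ is invariant under complex conjugation $c$ and descends to a Hilbert eigenform of parallel weight two. This form is supercuspidal at $v'$. By Jacquet--Langlands it occurs on a Shimura curve split at $v$, where the quaternion algebra is ramified at $v'$ or not according to parity. Hence all these eigenforms give modular points. The Hecke algebras at finite level are reduced and $p$-torsionfree. So our element acts by zero at every finite level, and therefore on the patched module.
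\end{proof}

In particular every Schur $\bar\rho$ is, up to twist and extension of scalars, of the form $\bar r|_{\Gamma_F}$.

\subsection{Restriction to the Borel subgroup}

We write $\pi(N) := \ker(\pi \to \pi_N)$, and we quote the following from \cite{Pas} Thms.\ 4.3, 4.4, and 5.4.
\begin{itemize}
  \item[(G)] Let $\tau$ be an infinite dimensional irreducible admissible representation of $G$ in characteristic $p$, and let $V$ be a smooth representation of $G$ with $V^N = 0$. Then $\Hom_G(\tau,V) = \Hom_B(\tau(N),V)$.
\end{itemize}
It is proved there over $\bar\bF_p$. Our version follows by passing to $V[p]$ and extending scalars.

\begin{lemma}\label{borel}
Restriction from admissible $G$-representations over $W/p^n$ to $B$-representations is fully faithful modulo negligible representations.
\end{lemma}
\begin{proof}
Let $\pi = \pi^c$ and $\pi' = \pi'^c$ be admissible. We have to show that any $B$-map $f : \pi(N) \to \pi'$ extends uniquely to a $G$-map $\pi \to \pi'$. Uniqueness follows from $\pi'^N = 0$. Let $I$ be an injective hull of $\pi'$, and let $\pi'' \subseteq I$ be the preimage of $(I/\pi')^N$. Then $\Hom_G(\delta,\pi'') = \mathrm{Ext}^1_G(\delta,\pi'') = 0$ for negligible $\delta$. Any $G$-map $\pi \to \pi''$ has its image in $\pi'$. So it suffices to extend $f$ to a map into $\pi''$.

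By Zorn's lemma there is a maximal subrepresentation $\pi_1 \subseteq \pi$ with a $G$-map $f_1 : \pi_1 \to \pi''$ which agrees with $f$ on $\pi_1(N)$. If $\pi_1 \neq \pi$ then, by admissibility, we find $\pi_2 \supset \pi_1$ with irreducible quotient $\tau$. Let $0 \to \pi'' \to V \to \tau \to 0$ be the pushout along $f_1$, and let $g : \pi_2 \to V$ be the canonical map. The map $g - f$ on $\pi_2(N)$ kills $\pi_1(N)$. Since $\pi''^N = 0$ it kills $\pi_2(N) \cap \pi_1$. Hence it induces a $B$-equivariant section $\tau(N) \to V$. This extends to a $G$-equivariant section $\sigma : \tau \to V$. For infinite dimensional $\tau$ we use (G). Otherwise $\tau(N) = 0$ and the extension splits. Now $g - \sigma$ extends $f_1$ to $\pi_2$ and agrees with $f$ on $\pi_2(N)$, a contradiction.
\end{proof}

\subsection{The functor $\cK$}

We now remove the auxiliary field $C$. Let $j : Z_C \to \hN_C$ be the inclusion.

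\begin{lemma}\label{absolute}
Let $E$ be a $\Lambda$-module with an action of a finite coefficient ring $A$, and let $\rho$ be defined over $A$. There is a natural $P$-equivariant isomorphism $\Phi^i(j_!(\rho^{(d)} \otimes_A E))_! \cong \cK^i(\rho,E_!)$.
\end{lemma}
\begin{proof}
Let $S$ be a strictly totally disconnected space over $k$ with a pseudo-uniformizer $u$. Then $u$ defines a quasicompact map from $S_C$ to the punctured disc $\bD^1 \setminus \{0\}$ over $C$. For $f \in W(\cO(S))/p^n$ and $\lambda \in \mathfrak{t}$ the product $\lambda f$ is a section of $\bA$ near the end $|u| \to 1$. It therefore has a boundary class in $H^1_c(S_C,\bA)$. If $f$ lies in $W(\cO^{\circ\circ})$ then this section extends to all of $S_C$ and vanishes near the other end, so that the class is zero. We obtain a $W(\cO^+(S))$-linear map
\begin{equation}\label{f:boundary}
  \bB(S) \otimes_W \Lambda \longrightarrow H^1_c(S_C,\bA) \ ,
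\end{equation}
which is independent of $u$ and functorial in $S$.

We claim that it is bijective and that the other $H^i_c(S_C,\bA)$ vanish. We may assume that $n = 1$. By Lemma \ref{disc}.ii and excision, $R\Gamma_c(\bD^1 \setminus \{0\},\bA)$ is concentrated in degree one, where it is free on the boundary classes of the $u^a$ with $a \leq 0$. Above each closed annulus the sections of $\bA$ on $S_C$ are obtained by the flat base change $k[u^{1/p^\infty}] \to \cO^+(S)$. This proves the claim.

All modules in this computation are flat over $\Lambda$. Hence, for $S \to Z$, the complex $R\Gamma_c(S_C,\rho^{(d)} \otimes_A E)$ is the module $(\rho^{(d)} \otimes_A E \otimes_W \bB)(S)$ placed in degree one. We apply this to a pro-\'etale hypercovering of the quasicompact space $Z$ by such $S$. The equivariance follows from the linearity and functoriality of \eqref{f:boundary}.
\end{proof}

The module $\Lambda_!$ is nonzero and flat, hence free, over $W/p^n$. So any $W/p^n$-module $M$ is naturally a direct summand of $M \otimes_W \Lambda_!$. Lemma \ref{disc}.i therefore shows that $\cK^i = 0$ for $i > d$.

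\begin{proposition}\label{K}
Let $\rho : \Gamma_F \to \GL_2(A)$ be Schur, with $A$ finite.
\begin{itemize}
  \item[i.] Modulo negligible representations, $\cK(\rho,-)$ is an exact and fully faithful functor from $A$-modules to $A$-linear $P$-representations.
  \item[ii.] If $\bar\rho$ is irreducible then $\cK(\rho,-)$ is exact, $\cK(\rho,M)^N = 0$, and $\ell^*(\cK(\rho,M)) = 0$.
  \item[iii.] In the situation of Thm.\ \ref{global} we have $\zeta = \varepsilon\det\rho$. For every open ideal $\fa$ there is a $\bT/\fa$-module $M_\fa$ with $\tpi[\fa]|_P \sim \cK(\rho,M_\fa)$. This is an isomorphism if $\bar\rho$ is irreducible.
\end{itemize}
\end{proposition}
\begin{proof}
We begin in the global situation. By Prop.\ \ref{sym} and \eqref{f:ff} we have $J^0(\tpi[p^n] \otimes \Lambda)|_Z = \rho^{(d)} \otimes_\bT E$, where $E = E_!$ is the union of the modules attached to the open ideals $\fa \ni p^n$. By (B) the higher $J^b$ vanish. We combine Prop.\ \ref{inversion}, excision of the origin, and Lemma \ref{absolute}. As $d \geq 2$ we obtain
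\begin{equation}\label{f:global}
  \cK(\rho,E) = \tpi[p^n] \otimes \Lambda_! \ , \quad \cK^1(\rho,E) = \eta^{-1} \otimes \ell^0(\tpi[p^n]) \otimes \Lambda_! \ , \quad \cK^i(\rho,E) = 0 \ \text{for $i \neq 1,d$.}
\end{equation}
In particular an element of $\bT$ which kills $E$ kills $\tpi[p^n]$. So the last assertion of Prop.\ \ref{sym} gives $\zeta = \varepsilon\det\rho$. Also $E \neq 0$, so that $E$ contains a copy of $\bF$.

We show by induction on $i < d$ that all $\cK^i(\rho,M)$ are negligible. If this holds for $i-1$ then $\cK^i(\rho,\bF) \to \cK^i(\rho,E)$ has a negligible kernel. So $\cK^i(\rho,\bF)$ is negligible by \eqref{f:global}, and the general case follows by d\'evissage. If $\bar\rho$ is irreducible then, by (C), the same argument shows that these $\cK^i$ vanish and that $\cK(\rho,\bF)^N = 0$. These statements only depend on $\bar\rho$. By Lemma \ref{dense} and \eqref{f:twist} they hold for every Schur, resp.\ irreducible, $\bar\rho$. This proves the exactness in i.\ and ii.\ as well as $\cK(\rho,M)^N = 0$.

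Now let $\rho$ be as in the assertion, with $p^nA = 0$. The second spectral sequence in Prop.\ \ref{inversion} gives natural isomorphisms
\begin{equation}\label{f:back}
  J^0(\cK(\rho,M) \otimes \Lambda)|_Z = \rho^{(d)} \otimes_A M \otimes \Lambda \qquad\text{and}\qquad J^b(\cK(\rho,M) \otimes \Lambda)|_Z = 0 \ \text{for $b > 0$.}
\end{equation}
For irreducible $\bar\rho$ it degenerates on all of $\hN$, and its fibre at the origin gives $\ell^*(\cK(\rho,M)) = 0$. This completes ii.

Faithfulness follows from \eqref{f:back}. Let $f : \cK(\rho,M) \to \cK(\rho,M')$ be a map in the quotient category. By \eqref{f:back} and \eqref{f:ff} the map $J^0(f \otimes \Lambda)|_Z$ comes from a map $g : M \otimes \Lambda \to M' \otimes \Lambda$. By the first spectral sequence in Prop.\ \ref{inversion}, any $V$ with $J^b(V)|_Z = 0$ for $b > 0$ is naturally recovered from $J^0(V)|_Z$ up to negligible representations. Hence $f \otimes \Lambda_! = \cK(\rho,g_!)$. We choose $W$-linear maps $W/p^n \to \Lambda_! \to W/p^n$ whose composite is the identity. Composing with them we find that $f = \cK(\rho,g_0)$ for a map $g_0 : M \to M'$. This completes i.

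Finally, exactness and \eqref{f:global} give $\tpi[\fa] \otimes \Lambda_! \sim \cK(\rho,E[\fa])$. So $\tpi[\fa]$ is a direct summand of $\cK(\rho,E[\fa])$ in the quotient category. By i.\ the corresponding idempotent comes from $E[\fa]$, and we let $M_\fa$ be its image. For irreducible $\bar\rho$ we even have $\tpi[\fa] \otimes \Lambda_! = \cK(\rho,E[\fa])$. By ii.\ neither $\tpi[\fa]$ nor $\cK(\rho,M_\fa)$ then has $N$-invariants or $N$-coinvariants. So they are isomorphic.
\end{proof}

\subsection{The proofs of the main results}

\begin{proof}[Proof of Thm.\ \ref{local} and Thm.\ \ref{global}]
We view $\cK(\rho,M)$ as a $B$-representation on which the centre acts by $\varepsilon\det\rho$. A finite module $M$ is called \emph{good} if $\cK(\rho,M) \sim \pi|_B$ for an admissible $G$-representation $\pi$. For irreducible $\bar\rho$ we require an isomorphism here. For good $M$ we put $\Pi(\rho,M) := \pi^c$. By Lemma \ref{borel} this is unique and functorial, and direct summands of good modules are good. By Prop.\ \ref{K} it has all the properties in Thm.\ \ref{local}.

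Consider the modules $M_\fa$ in Prop.\ \ref{K}.iii. By Prop.\ \ref{K}.i they are the submodules $M[\fa]$ of one discrete $\bT$-module $M$. A decomposition of $M[\fm]$ into nonzero summands gives one of the admissible representation $\tpi[\fm]^c$. Hence $M[\fm]$ is finite, and the dual of $M$ is finitely generated. So the $M[\fa]$ are good, and Thm.\ \ref{global} follows by passing to the union.

It remains to show that all finite modules are good. We may assume that $A = R$ and that $\rho$ is universal. By the previous paragraph, Lemma \ref{dense}, and \eqref{f:twist}, the module $\bF$ is good. Let $M'$ be good. An embedding $\bF \to M'$ induces a map of $G$-representations by Lemma \ref{borel}, and its cokernel shows that $M'/\bF$ is good. By induction all quotients of $M'$ are good. Taking kernels we see that all submodules are good. In particular $R/\mathrm{Ann}(M')$, which embeds into a finite sum of copies of $M'$, is good.

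Let $f \in R$ annihilate all good modules, and let $x$ be a modular point. After extending scalars and twisting, $x$ factors through a Hecke algebra $\bT$ as in section \ref{sec:setting}. The element $f$ kills the corresponding module $M$, so that $f\tpi$ is negligible. The eigenform belonging to $x$ is infinite dimensional at $v$. It gives a nonnegligible $p$-divisible subrepresentation of $\tpi$ on which $f$ acts by $x(f)$. Hence $x(f) = 0$. By Lemma \ref{dense} we conclude that $f = 0$.

So the annihilators of the good modules are closed ideals with intersection zero, and they are stable under finite intersections. Since $R$ is compact, every open ideal contains one of them. Therefore every finite $R$-module is good.
\end{proof}

\begin{proof}[Proof of Cor.\ \ref{banach}]
i. Put $V := \Pi(\rho,L/\fo)$. It has no negligible quotients, so it is divisible. Its $p$-torsion contains the nonnegligible admissible representation $V_1 := \Pi(\rho,p^{-1}\fo/\fo)$. The quotient $V[p]/V_1$ is negligible, so it embeds into $H^1(\SL_2(F),V_1)$. This group is finite, as one sees from the action of $\SL_2(F)$ on the tree. Hence $V$ is admissible, and i.\ follows.

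ii. An isogeny $\rho \to \rho'$ induces an isogeny $\rho^{(d)} \to \rho'^{(d)}$, and hence an isomorphism $\Pi(\rho) \cong \Pi(\rho')$ by Lemma \ref{borel}. Conversely, given such an isomorphism, multiplication by some $p^c$ on $\Pi(\rho,L/\fo)$ factors through $\Pi(\rho',L/\fo)$. We pass to $p^n$-torsion and apply \eqref{f:back} and Lemma \ref{rigid}.i. It follows that multiplication by $p^c$ on the $\Gamma_F$-module $\rho/p^n$ factors through a direct sum of copies of $\rho'/p^n$. For $n > c$ some composite $\rho/p^n \to \rho'/p^n \to \rho/p^n$ is therefore nonzero modulo $p^{c+1}$. By compactness there are maps $\rho \to \rho' \to \rho$ with nonzero composite. Since $\rho$ is Schur this composite is a scalar, and so $\rho[1/p] \cong \rho'[1/p]$.

iii. We extend scalars to $\fo$ and let $\mathfrak{p}$ be the kernel of $x$. By (A) the space in question is $\Hom_\fo(L/\fo,\tpi[\mathfrak{p}])[1/p]$. By Thm.\ \ref{global} we have $\tpi[\mathfrak{p}]^c \cong \Pi(\rho,M[\mathfrak{p}])$, and the superscript $c$ can be dropped if $\bar\rho$ is irreducible. The module $M[\mathfrak{p}]$ is the sum of some $(L/\fo)^m$ and a finite module. The functor $\Hom_\fo(L/\fo,-)[1/p]$ is exact on admissible representations. It sends the negligible ones with a central character to finite dimensional spaces.
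\end{proof}

\subsection{Adjoint functors}

The fibre at the origin brings us back to the functors of \cite{SS}.

\begin{corollary}
Suppose that $\bar\rho$ is irreducible, and let $M$ be finite and killed by $p$. Then both the left and the right adjoint of derived parabolic induction vanish on $\Pi(\rho,M)$.
\end{corollary}
\begin{proof}
For the left adjoint this is Prop.\ \ref{K}.ii. On admissible representations the right adjoint is a shift and twist of the left adjoint for the opposite Borel subgroup (\cite{HMS}, appendix).
\end{proof}

Several questions remain open. We have not treated $p = 2$ or residual representations with nonscalar endomorphisms, for which \eqref{f:schur} fails. We have not shown that $\Pi(\rho)$ is topologically irreducible when $\rho$ is irreducible. Nor have we determined its locally algebraic vectors, which should be nonzero exactly when $\rho$ is de Rham with regular Hodge--Tate weights.

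\begin{thebibliography}{BHHMS}

\bibitem[AL]{AL}
Ansch\"utz J., Le Bras A.-C.: \emph{A Fourier transform for Banach--Colmez spaces}. arXiv:2111.11116

\bibitem[BIP]{BIP}
B\"ockle G., Iyengar A., Pa\v{s}k\={u}nas V.: \emph{On local Galois deformation rings}. Forum Math.\ Pi 11 (2023)

\bibitem[BHHK]{BHHK}
Breuil C., Herzig F., Hu Y., Koziol K., Morra S., Schraen B., Shin S.\,W.: \emph{To be or not to be local}. arXiv:2606.28818

\bibitem[BHHMS]{BHHMS}
Breuil C., Herzig F., Hu Y., Morra S., Schraen B.: \emph{Multivariable $(\varphi,\cO_K^\times)$-modules and local-global compatibility}. arXiv:2211.00438

\bibitem[BP]{BP}
Breuil C., Pa\v{s}k\={u}nas V.: \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}. Memoirs AMS 216 (2012)

\bibitem[CEG]{CEG}
Caraiani A., Emerton M., Gee T., Geraghty D., Pa\v{s}k\={u}nas V., Shin S.\,W.: \emph{Patching and the $p$-adic local Langlands correspondence}. Cambridge J.\ Math.\ 4 (2016)

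\bibitem[Car]{Car}
Carayol H.: \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}. Ann.\ Sci.\ ENS 19 (1986)

\bibitem[Col]{Col}
Colmez P.: \emph{Repr\'esentations de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules}. Ast\'erisque 330 (2010)

\bibitem[CW]{CW}
Colmez P., Wang S.: \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}. arXiv:2104.09200

\bibitem[DHKZ]{DHKZ}
Daniels P., van Hoften P., Kim D., Zhang M.: \emph{Igusa stacks and the cohomology of Shimura varieties II}. arXiv:2603.24921

\bibitem[Dri]{Dri}
Drinfeld V.: \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}. Amer.\ J.\ Math.\ 105 (1983)

\bibitem[Eme]{Eme}
Emerton M.: \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\mathbb{Q}}$}. Preprint 2011

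\bibitem[EP]{EP}
Emerton M., Pa\v{s}k\={u}nas V.: \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}. J.\ \'Ec.\ polytech.\ Math.\ 7 (2020)

\bibitem[Far]{Far}
Fargues L.: \emph{Simple connexit\'e des fibres d'une application d'Abel--Jacobi et corps de classes local}. Ann.\ Sci.\ ENS 53 (2020)

\bibitem[FS]{FS}
Fargues L., Scholze P.: \emph{Geometrization of the local Langlands correspondence}. arXiv:2102.13459

\bibitem[GK]{GK}
Gee T., Kisin M.: \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}. Forum Math.\ Pi 2 (2014)

\b\bibitem[Hey]{Hey}
Heyer C.: \emph{The left adjoint of derived parabolic induction}. Math.\ Z.\ 305 (2023)

\bibitem[HMS]{HMS}
Hoff M., Meier S.\,D., Spie{\ss} M.: \emph{On the right derived functors of ordinary parts} (with an appendix joint with C.\ Heyer). arXiv:2508.14598

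\bibitem[Kim]{Kim}
Kim D.: \emph{Uniqueness and functoriality of Igusa stacks}. arXiv:2504.15542

\bibitem[Kis]{Kis}
Kisin M.: \emph{Deformations of $G_{\Qp}$ and $\GL_2(\Qp)$ representations}. Ast\'erisque 330 (2010)

\bibitem[Lau]{Lau}
Laumon G.: \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}. Duke Math.\ J.\ 54 (1987)

\bibitem[Man]{Man}
Mann L.: \emph{A $p$-adic 6-functor formalism in rigid-analytic geometry}. arXiv:2206.02022

\bibitem[Pas]{Pas}
Pa\v{s}k\={u}nas V.: \emph{On the restriction of representations of $\GL_2(F)$ to a Borel subgroup}. Compositio Math.\ 143 (2007)

\bibitem[SS]{SS}
Scherotzke S., Schneider P.: \emph{Derived parabolic induction}. Bull.\ London Math.\ Soc.\ 54 (2022)

\bibitem[Sch1]{Sch1}
Scholze P.: \emph{$p$-adic Hodge theory for rigid-analytic varieties}. Forum Math.\ Pi 1 (2013)

\bibitem[Sch2]{Sch2}
Scholze P.: \emph{On the $p$-adic cohomology of the Lubin--Tate tower}. Ann.\ Sci.\ ENS 51 (2018)

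\bibitem[Sch3]{Sch3}
Scholze P.: \emph{\'Etale cohomology of diamonds}. arXiv:1709.07343

\bibitem[Ski]{Ski}
Skinner C.: \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}. Documenta Math.\ 14 (2009)

\bibitem[Zha]{Zha}
Zhang M.: \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}. arXiv:2309.05152

\end{thebibliography}
\end{document}
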